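\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\BA}{\mathrm{BA}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\Loop}{\mathsf{Loop}}
\newcommand{\Bub}{\mathsf{Bub}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cc}{\mathsf c}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}
\newcommand{\sm}{\mathsf m}
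\newcommand{\uX}{\underline X}
\newcommand{\uY}{\underline Y}
\newcommand{\bg}{\bar\gamma}
\DeclareMathOperator{\tr}{tr}

\title{Annulus crossing formulae for all polychromatic arm events}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the scaling limit of critical site percolation on the triangular lattice, we compute the probability that an annulus is crossed by disjoint paths with any prescribed cyclic sequence of colors in which both colors appear. All these probabilities are read off from one theta series. In particular, we prove Cardy's 2002 prediction for the law of the number of crossing clusters. Sun, Xu and Zhuang had obtained the case of one path of each color. For $k$ paths of a single color, we find the first correction term in thin annuli for every $k$. The proof cuts the Brownian annulus along successive SLE$_6$ explorations. This turns the crossing probabilities into traces of powers of a Cauchy-type operator, which we evaluate by an explicit similarity transformation.
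\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Critical site percolation on the triangular lattice has a conformally invariant scaling limit~\cite{Smi01,CN07}. The limiting probability that an annulus is crossed by disjoint paths of prescribed colors is therefore a function of its modulus. When both colors are prescribed, the decay rates of these functions have been known since~\cite{SW01}. The functions themselves are harder to find.

Using the Coulomb gas method, Cardy~\cite{Car02} predicted the law of the number of clusters crossing an annulus, or equivalently the probability of $2n$ arms of alternating colors for every $n$; see also~\cite{Car06,DJS09}. Dub\'edat~\cite{Dub04} described the case $n=1$ by a PDE. Sun, Xu and Zhuang~\cite{SXZ24} proved that case through Liouville quantum gravity (LQG), along with formulae for one and for two black arms. They listed $n\ge2$ as an open problem lying outside the scope of their method. Since then, Miller and Werner~\cite{MW26} have found explicit solutions of the SLE$_6$ equations behind the annulus crossing formula and the backbone exponent of~\cite{NQSZ23}. Cai~\cite{Cai26} has characterized the monochromatic exponents for three or more arms as spectral thresholds. To our knowledge, no exact annulus crossing formula has been proved for an event with three or more arms.

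In this paper we prove Cardy's prediction for all $n$. We then extend it to every color sequence containing both colors, including those of odd length and those with repeated colors.

\subsection{Main results}

Color the sites of the triangular lattice of mesh $\delta$ black or white, independently and with equal probability. Consider the annulus $\{r<|z|<R\}$, and put
\[
\tau=\tfrac1{2\pi}\log\tfrac Rr,\qquad \tilde q=e^{-2\pi\tau},\qquad q=e^{-\pi/\tau},\qquad \eta(2i\tau)=\tilde q^{\frac1{12}}\prod_{n\ge1}(1-\tilde q^{2n}).
\]
For a word $\sigma\in\{B,W\}^j$, let $\mathcal A_\sigma$ be the event that $j$ disjoint paths cross the annulus, with colors given by $\sigma$ in counterclockwise order. Write $p_\sigma(\tau)=\lim_{\delta\to0}\P[\mathcal A_\sigma]$. We call $\sigma$ \emph{polychromatic} if it contains both letters.

Let $T_m$ be the Chebyshev polynomials, $T_m(\cos\theta)=\cos m\theta$. Our formulae involve the entire function
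\begin{equation}\label{eq:Z}
Z(t)=\frac1{\sqrt3\,\eta(2i\tau)}\sum_{m\in\Z}T_{|m|}\Big(\frac{\sqrt3}2t\Big)\,\tilde q^{\frac{m^2}{12}}
=\frac2{\prod_{n\ge1}(1-q^n)}\sum_{n\in\Z}q^{\frac{(12n+\rho(t))^2-1}{24}},
\end{equation}
where $\rho(t)=\frac6\pi\arccos(\frac{\sqrt3}2t)$. The two series are the closed and open channel expansions, and they agree by Poisson summation. We write $[t^j]f$ for the coefficient of $t^j$ in $f$.

Let $N$ be the number of black clusters of the annulus that cross it. As in~\cite{Car02}, a cluster that surrounds the hole is not counted.

\begin{theorem}\label{thm:cardy}
For all $n\ge1$ and $\tau>0$,
\[
\lim_{\delta\to0}\P[N=n]=[t^{2n}]Z(t)=\frac{3^{n-\frac12}}{\eta(2i\tau)}\sum_{s\ge n}(-1)^{s-n}\frac{2s}{s+n}\binom{s+n}{2n}\tilde q^{\frac{s^2}3}.
\]
\end{theorem}

When both colors cross, list the crossing clusters in counterclockwise order. Write the color of each one as many times as the maximal number of disjoint crossings it contains. This gives a cyclic word $\mathsf w$. For a word $w$, let $[w]$ be the set of its rotations. Let $c_\sigma(M)$ be the number of words in $\{B,W\}^M$ having a rotation that contains $\sigma$ as a subsequence.

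\begin{theorem}\label{thm:all}
Put $z_M=\frac12[u^M]Z(u-1)$. For every polychromatic word $w$ of length $M$, we have $\lim_{\delta\to0}\P[\mathsf w=[w]]=|[w]|\,z_M$. For every polychromatic $\sigma$ of length $j$,
\begin{equation}\label{eq:main}
p_\sigma(\tau)=\sum_{M\ge j}c_\sigma(M)z_M=\frac1{\sqrt3\,\eta(2i\tau)}\sum_{m\ge j}a_\sigma(m)\,\tilde q^{\frac{m^2}{12}},
\end{equation}
where $a_\sigma(m)=\sum_{M=j}^mc_\sigma(M)\,[u^M]\,T_m\big(\tfrac{\sqrt3}2(u-1)\big)$.
\end{theorem}

The first term of~\eqref{eq:main} gives the amplitude in front of the arm exponent:
\[
p_\sigma(\tau)\sim\tfrac12\,|[\sigma]|\;3^{\frac{j-1}2}\,(r/R)^{\frac{j^2-1}{12}}\qquad\text{as }r/R\to0 .
\]
As an example, take $k$ black arms and one white arm. Then $c_\sigma(M)=2^M-1-\sum_{i<k}\binom Mi+1_{M<k}$, so
\begin{equation}\label{eq:BkW}
p_{B^kW}(\tau)=\frac12\Big(Z(1)-Z(0)-\sum_{i=0}^{k-1}\frac{Z^{(i)}(0)-Z^{(i)}(-1)}{i!}\Big).
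\end{equation}
For $k=1$ this is the formula for $p_{BW}$ in~\cite{SXZ24}, which our proof does not use. Equation~\eqref{eq:BkW} also controls the monochromatic events in thin annuli.

\begin{corollary}\label{cor:mono}
Fix $k\ge1$, and let $p_{B^k}(\tau)$ stand for either the upper or the lower limit of $\P[\mathcal A_{B^k}]$. As $\tau\to0$,
\[
p_{B^k}(\tau)=1-\sum_{i=0}^{k-1}[t^i]\,q^{\frac{\rho(t)^2-1}{24}}+O(\tau^{1-k}q^{\frac23}).
\]
\end{corollary}

The sum is $q^{1/3}$ times a polynomial of degree $k-1$ in $\tau^{-1}$. For $k=2$ the polynomial is $1+\frac{3\sqrt3}4\tau^{-1}$, in agreement with the backbone formula of~\cite{SXZ24}. For $k=3$ it is $1+(\frac{3\sqrt3}4-\frac9{8\pi})\tau^{-1}+\frac{27}{32}\tau^{-2}$.

\subsection{Proof strategy based on cutting the annulus open}

We keep the starting point of~\cite{ARS22,SXZ24}. A function of the modulus is determined by the law of the two boundary lengths of the Brownian annulus weighted by that function. In~\cite{SXZ24} this law is found by cutting along loops around the hole. We cut along the crossings instead, in three steps.

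First, we apply color switching~\cite{ADA99,SW01} around the whole annulus. This reduces both theorems to the law of the number $J$ of crossing interfaces. Odd values of $J$ are needed too, and they come from percolation with an antiperiodic boundary condition.

Second, we show that SLE$_6$, run on the Brownian annulus until it reaches the other boundary, leaves behind a quantum disk. For random maps this is the peeling step that joins the two boundaries. In the continuum we deduce it from Wu's welding theorem for SLE bubbles~\cite{Wu23} and a comparison of capacity time with quantum natural time. The later crossings are explored inside a disk, where the results of Gwynne and Miller~\cite{GM18} apply.

Third, after a Laplace transform each crossing acts as an integral operator $K$ with kernel proportional to $V(p')/(p+p')$, and the event $J=j$ corresponds to the trace of $K^j$. Kernels of this shape are familiar from the $O(n)$ matrix model~\cite{Kos89}. We show that $K$ is similar to the same operator at shifted parameters, by a transformation of Darboux type. A commutator trace computation in the style of Helton and Howe~\cite{HH73} then gives a difference equation, which we solve by Fourier transform.

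\subsection{Outlook and perspectives}

\begin{itemize}
\item Theorem~\ref{thm:all} and~\cite{SXZ24} together cover every color sequence except $B^k$ and $W^k$ with $k\ge3$. For these we have not obtained an exact formula, only Corollary~\ref{cor:mono}. Color switching loses control when all crossings have one color, because there is then no canonical family of crossings. Any such formula would have to produce the exponents of~\cite{Cai26}, for which no closed form is known.
\item The series~\eqref{eq:Z} belongs to a family predicted for loop models with two boundaries~\cite{DJS09}. It would be interesting to extend our argument to CLE$_\kappa$ with $\kappa\ne6$.
\end{itemize}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:perc} contains the lattice arguments and Section~\ref{sec:lqg} states the results we use from LQG. Section~\ref{sec:first} treats the first crossing. Section~\ref{sec:derive} proves the main results, given a trace identity that is established in Section~\ref{sec:trace}.

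\section{Critical percolation and color switching}\label{sec:perc}

We take $R=1$ and view percolation as a coloring of hexagons. Let $A_\delta$ be a union of hexagons bounded by two disjoint simple curves within $O(\delta)$ of the two circles. Arm events are monotone in the annulus and our formulae are continuous in $\tau$, so the choice of discretization does not matter. A \emph{crossing} is a simple curve from the midpoint of an outer boundary edge to the midpoint of an inner one, through the centers of a self-avoiding sequence of adjacent hexagons. Crossings are \emph{disjoint} if they share no hexagon.

\subsection{Reduction to the number of crossing interfaces}

Draw the universal cover of $A_\delta$ as a horizontal strip with the outer boundary at the bottom, and let $\sT$ be the deck transformation to the right. Write $\cc<\cc'$ if the two crossings are disjoint and $\cc'$ is to the right of $\cc$. Let $\P^{(j)}$ be the uniform law on colorings of the cover that are preserved by $\sT$ if $j$ is even, and reversed by $\sT$ if $j$ is odd. For even $j$ this is ordinary percolation on $A_\delta$.

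In both models the interfaces between the colors project to $A_\delta$. Let $J$ be the number of those that join the two boundaries. Under $\P^{(j)}$ it has the parity of $j$, and for ordinary percolation $J=2N$. If $J\ge2$, these interfaces cut the annulus into $J$ sectors. On the cover each sector contains exactly one crossing cluster, and the colors of these clusters alternate.

The maximal number of disjoint monochromatic crossings has an exponential tail, uniformly in $\delta$, in both models. Indeed, cover the middle circle by finitely many small disks. Each crossing gives an arm across a small annulus around one of them, and the RSW and BK inequalities apply there. In particular, $J$ and the length of $\mathsf w$ have such tails.

\begin{lemma}\label{lem:switch}
There are numbers $z_M^\delta\ge0$, $M\ge2$, vanishing for large $M$, such that
\[
\P[\mathsf w=[w]]=|[w]|\,z_M^\delta\qquad\text{and}\qquad \P^{(j)}[J=j]=2\sum_{M\ge j}\binom Mjz_M^\delta
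\]
for every polychromatic $w$ of length $M$ and every $j\ge2$.
\end{lemma}

\begin{proof}
A \emph{chain} is a sequence of crossings $\cc_1<\dots<\cc_M<\cc_{M+1}=\sT\cc_1$, taken modulo $\sT$. We fix a representative of each chain. Call the chain \emph{tight} if each $\cc_{i+1}$ is the leftmost monochromatic crossing among those $>\cc_i$.

Let $S_i$ be the set of hexagons strictly to the right of $\cc_i$ and weakly to the left of $\cc_{i+1}$. By the usual property of leftmost crossings, the $i$th condition depends only on the colors in $S_i$. Reversing these colors preserves the condition and changes the color of $\cc_{i+1}$. The sets $S_1,\dots,S_M$ partition a fundamental domain, on which the colors are independent and uniform in both models. So the probability that a given chain is tight, with prescribed colors for $\cc_2,\dots,\cc_{M+1}$, depends neither on these colors nor on the model. Define $Mz^\delta_M$ as the sum of this probability over all chains of length $M$.

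Suppose $J\ge2$. A tight chain cannot skip a sector, and it enters each sector through its leftmost crossing. By induction, its $i$th crossing in the sector is weakly to the left of the $i$th member of any disjoint family there. It therefore uses a maximal family. Hence there is exactly one tight chain up to the $M$ cyclic relabelings. It has $J$ color changes, and for ordinary percolation it spells $\mathsf w$. Conversely, a tight chain with at least two color changes forces $J\ge2$.

On $\{\mathsf w=[w]\}$, exactly $M/|[w]|$ of the relabelings spell $w$. This gives the first identity. In the model of parity $j$, there are $2\binom Mj$ choices of colors that produce $j$ changes along $\cc_1,\dots,\cc_{M+1}$. This gives the second.
\end{proof}

\subsection{SLE$_6$ description of the crossing events}

A \emph{quad} is a simply connected domain with a left, bottom, right and top side. In a quad $\cQ$, run chordal SLE$_6$ from the bottom left to the top right corner until it hits the top or the right side. If it hits the top first, let $\cQ'$ be the unexplored quad, whose left side is the right boundary of the curve. Put $\pi_0=1$ and
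\begin{equation}\label{eq:pi}
\pi_n(\cQ)=\E[\pi_{n-1}(\cQ');\ \text{the top is hit first}].
\end{equation}
Then $\pi_n(\cQ)$ is the limiting probability of $n$ disjoint crossings from bottom to top with any prescribed colors~\cite{SW01,CN07}.

Let $H\subset\D$ be the closure of a Jordan domain containing $0$. Run radial SLE$_6$ from $1$ until it hits $H$. Let $E$ be the event that an arc of $\partial\D$ is still on the boundary of the unexplored component of $0$. On $E$, removing $H$ from this component leaves a quad $\cQ$. Its bottom is that arc, its top is $\partial H$, and its other sides are the two sides of the hull. For $j\ge2$ set
\begin{equation}\label{eq:F}
F_j(\tau)=\E[\pi_{j-2}(\cQ);E].
\end{equation}
By the locality of SLE$_6$ in doubly connected domains~\cite{Dub04,Zha04}, this depends only on the modulus $\tau$ of $\D\setminus H$.

\begin{lemma}\label{lem:limit}
For $j\ge2$, we have $\lim_{\delta\to0}\P^{(j)}[J\ge j]=F_j(\tau)$.
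\end{lemma}

\begin{proof}
Let $o$ be a lift of an outer boundary vertex near $1$. Let $\mathcal E$ be the event that there are crossings $\cc_1<\dots<\cc_j$ starting between $o$ and $\sT o$, with alternating colors and with $\cc_1$ black. Under $\P^{(j)}$ the crossing $\sT^{-1}\cc_j$ is then white, so $\mathcal E$ implies $J\ge j$. Conversely, suppose that $J\ge j$ and that no crossing interface starts at $o$. The interfaces starting between $o$ and $\sT o$ are flanked by crossings from $J+1$ consecutive sectors, so $\mathcal E$ holds. Thus $\P^{(j)}[J\ge j]=\P^{(j)}[\mathcal E]+o(1)$.

Let $\cc_+$ be the leftmost black crossing starting to the right of $o$, and $\cc_-$ the rightmost white crossing starting to the left of $o$. They bound the region revealed by the exploration path from $o$, run to the inner boundary with a white exterior on its left and a black exterior on its right. The event $\mathcal E$ holds exactly when $\cc_+<\sT\cc_-$ and the quad between these two crossings has $j-2$ disjoint crossings of alternating colors, the first one white.

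The condition $\cc_+<\sT\cc_-$ says that the revealed region projects injectively to $A_\delta$. This is the lattice version of $E$. On this event the exploration has the same law in both models, and the colors in the remaining quad are independent of it. The exploration converges to SLE$_6$ jointly with the remaining quad, and the conditional probability of the $j-2$ crossings converges to $\pi_{j-2}$. This is the passage to the limit of~\cite{SW01,CN07}, in which near-touchings are ruled out by the half-plane three-arm and the whole-plane six-arm bounds.
\end{proof}

Put $P_j=F_j-F_{j+2}=\lim_{\delta\to0}\P^{(j)}[J=j]$. The lemma shows that $F_j$ is non-increasing in $\tau$ and that $F_j\to0$ as $j\to\infty$. By RSW, $F_2(\tau)\to1$ as $\tau\to0$. Sections~\ref{sec:lqg}--\ref{sec:trace} are devoted to the following statement.

\begin{proposition}\label{prop:P}
For all $j\ge2$ and $\tau>0$, we have $P_j(\tau)=[t^j]Z(t)$.
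\end{proposition}

\section{Liouville quantum gravity surfaces and SLE$_6$}\label{sec:lqg}

Fix $\gamma=\sqrt{8/3}$, $Q=\frac\gamma2+\frac2\gamma=\frac54\gamma$ and $\bg=2Q-\gamma=\frac32\gamma$. The letter $C$ denotes positive constants that may change from line to line. They never depend on $j$, on boundary lengths, or on test functions.

\subsection{Liouville fields and quantum disks}

Let $h$ be a free boundary Gaussian free field on $\D$ with mean zero on $\partial\D$. The Liouville field $\LF^{\alpha,\beta}$ is the law of
\[
\phi=h-\alpha\log|z|-\beta\log|z-1|+\mathbf c,\qquad \mathbf c\sim e^{(\alpha+\frac\beta2-Q)c}dc .
\]
Let $\LF^{\alpha,\beta}(\ell)$ be its disintegration over the quantum boundary length. Integrating over $\mathbf c$ gives the total masses
\begin{equation}\label{eq:mass}
|\LF^{\gamma,\gamma}(\ell)|=C\ell^{-1/2},\qquad|\LF^{\bg,\gamma}(\ell)|=C\ell^{1/2},\qquad|\LF^{\bg,-\gamma/2}(\ell)|=C\ell^{-1}.
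\end{equation}
In the last case $\mathbf c$ has Lebesgue measure, so conditioning on $\ell$ does not change the law of the field modulo constants. Up to a constant factor, $\LF^{\gamma,\gamma}$ is the quantum disk with one bulk and one boundary marked point~\cite[Theorem 3.4]{ARS21}.

Take a quantum disk~\cite{DMS21} of boundary length $\ell_1+\dots+\ell_n$. Mark a uniform boundary point, and then further points so that the successive arcs have lengths $\ell_1,\dots,\ell_n$. We write $\QD(\ell_1,\dots,\ell_n)$ for the resulting law, multiplied by $(\ell_1+\dots+\ell_n)^{-5/2}$.

\subsection{SLE$_6$ explorations}

Run an independent SLE$_6$ on one of these surfaces, in quantum natural time $s$, and let $s_\infty$ be its duration. Let $X_s$ and $Y_s$ be the net changes of boundary length to the left and to the right of the tip, and let $\uX_s,\uY_s$ be their running infima. As long as part of the original boundary remains, the curve has swallowed lengths $-\uX_s$ and $-\uY_s$ of it, and the two sides of the hull have lengths $X_s-\uX_s$ and $Y_s-\uY_s$. Let $\cF_s$ be the filtration of $(X,Y)$.

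From now on, $\E$ refers to the law under which $X$ and $Y$ are independent L\'evy processes with no upward jumps and $\E e^{\lambda X_s}=\E e^{\lambda Y_s}=e^{s\lambda^{3/2}}$ for $\lambda\ge0$. This fixes the unit of natural time.

In the radial case, let $D_t$ be the unexplored component of $0$ at capacity time $t$. Let $g_t:D_t\to\D$ be the conformal map that fixes $0$ and sends the tip to $1$, and put $\phi_t=\phi\circ g_t^{-1}+Q\log|(g_t^{-1})'|$. The natural time $s(t)$ is continuous and strictly increasing in $t$. If the initial boundary length is $a$, then at natural time $s$ it is $\ell_s=a+X_s+Y_s$. Under $\E$, let $S_0$ be the first time that $\ell_s\le0$.

\begin{proposition}[\cite{GM18}]\label{prop:GM}
Let $S$ be a finite stopping time for $(\cF_s)$, and let $\Phi\ge0$ be $\cF_S$-measurable. Let $G\ge0$ be a function of the unexplored marked surface $\mathcal D_S$.
\begin{enumerate}[(a)]
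\item For chordal SLE$_6$ between the two marked points of $\QD(\ell_1,\ell_2)$,
\[
(\QD(\ell_1,\ell_2)\otimes\SLE)[\Phi G(\mathcal D_S);S<s_\infty]=\E\big[\Phi\,\QD(\ell_1+X_S,\ell_2+Y_S)[G];\ \uX_S>-\ell_1,\ \uY_S>-\ell_2\big].
\]
\item For radial SLE$_6$ from $1$ to $0$ and $\alpha=\gamma$,
\[
(\LF^{\alpha,\gamma}(a)\otimes\SLE)[\Phi G(\mathcal D_S);S<s_\infty]=\E\big[\Phi\,\LF^{\alpha,\gamma}(\ell_S)[G];\ S<S_0\big].
\]
\end{enumerate}
\end{proposition}

Part (a) is~\cite[Theorems 1.1 and 1.2]{GM18}. Part (b) is its radial form, obtained by weighting by the area and using the target independence of SLE$_6$; see also~\cite{MS19}. In capacity time, a different field is stationary.

\begin{proposition}[{\cite[Theorem 5.1]{MS16}}]\label{prop:MS}
Let $\phi=h-\bg\log|z|+\frac\gamma2\log|z-1|$ and run an independent radial SLE$_6$. For each $t$, the fields $\phi_t$ and $\phi$ have the same law modulo additive constants.
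\end{proposition}

We pass between the bulk insertions $\gamma$ and $\bg$ as in the proof of~\cite[Theorem 4.6]{ARS21}. For a simply connected $U\Subset\D$ containing $0$, let $\phi_U$ be the average of $\phi$ against harmonic measure on $\partial U$ seen from $0$. Let $\mathrm{CR}(U)$ be the conformal radius, and put
\[
M_U(\phi)=\exp\{(\bg-\gamma)(\phi_U+Q\log\mathrm{CR}(U))\}.
\]
Since $\gamma+\bg=2Q$, Girsanov's theorem shows that $M_U\cdot\LF^{\gamma,\beta}$ and $\LF^{\bg,\beta}$ give the same law to the field outside $U$. Moreover, $M_{\varepsilon\D}(\phi_t)=M_{g_t^{-1}(\varepsilon\D)}(\phi)$.

Now let $\varepsilon$ be small, and apply Proposition~\ref{prop:GM}(b) to $M_{\varepsilon\D}\,G$, where $G$ depends only on the field outside $\varepsilon\D$. On the right side this replaces $\gamma$ by $\bg$. It does so on the left side too. Indeed, let $t$ be the capacity time corresponding to $S$, and condition on the curve and on the field outside the ball whose radius is the power of two in $(e^{-t}/16,e^{-t}/8]$. By Koebe's theorem this ball lies in $D_t$ and contains $g_t^{-1}(\varepsilon\D)$, so the conditioning fixes $\Phi$, $t$ and $g_t$. Hence \emph{Proposition~\ref{prop:GM}(b) also holds for $\alpha=\bg$}. Weighting by $1/M_{\varepsilon\D}$ goes in the opposite direction.

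\subsection{The SLE$_{8/3}$ loop and the Brownian annulus}

Let $\Loop$ be Werner's measure~\cite{Wer08} restricted to simple loops in $\D$ that surround $0$. It is normalized so that, for simply connected $0\in U'\subset U\subset\D$, the loops contained in $U$ but not in $U'$ have mass $\log(\mathrm{CR}(U)/\mathrm{CR}(U'))$. Let $\Bub$ be the law of the SLE$_{8/3}$ bubble rooted at $1$ and conditioned to surround $0$. Let $\BA(a,b)$ be the free Brownian annulus with boundary lengths $a$ and $b$, whose total mass is $(2\sqrt{ab}(a+b))^{-1}$.

\begin{proposition}\label{prop:loop}
\begin{enumerate}[(a)]
\item Fix a curve generating a radial Loewner chain. For $\mathcal K$ sampled from $\Loop$, let $t$ be the first capacity time at which the curve hits $\mathcal K$. Then $(t,g_t(\mathcal K))$ has law $dt\times\Bub$.
\item Under $\LF^{\gamma,-\gamma/2}(\ell)\otimes\Bub$, the length $b$ of the bubble and the surface outside it have joint law $Cb^{-1/2}\,\QD(\ell,b)\,db$.
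\item Under $\LF^{\gamma,\gamma}(a)\otimes\Loop$, the length $b$ of the loop and the unmarked annulus outside it have joint law $Cab^{-1/2}\,\BA(a,b)\,db$.
\end{enumerate}
\end{proposition}

Part (a) is the bubble decomposition of~\cite{LW04}, applied to outer boundaries as in~\cite{Wer08}. One can also see it directly. Let $A$ be a hull away from $0$ and $1$, and let $f:\D\setminus A\to\D$ be conformal with $f(0)=0$. The loops first hit during $[t,t+\varepsilon]$ whose image under $g_t$ avoids $A$ have mass $|f'(1)|^2\varepsilon+o(\varepsilon)$, and $|f'(1)|^2$ is the $\Bub$-probability of avoiding $A$.

Part (b) is~\cite[Theorems 1.1 and 1.5]{Wu23} with weight $W=2$, for which the boundary insertion is $\gamma-2W/\gamma=-\gamma/2$. Part (c) is the welding theorem for the SLE$_{8/3}$ loop in~\cite{ARS22}. In both parts we have integrated out the disk inside the loop, which gives the factor $b^{-1/2}$.

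\begin{proposition}[{\cite[Theorems 1.3 and 1.6]{ARS22}}]\label{prop:KPZ}
Let $f:(0,\infty)\to[0,1]$ be measurable, and let $\tau$ be the modulus of the annulus. There is an even integrable function $\omega_f$ such that $\BA(a,b)[f(\tau)]=\omega_f(\log\frac ba)/(ab)$, and for $x>0$,
\begin{equation}\label{eq:KPZ}
\widehat f(x):=\int_0^\infty e^{-\frac{2\pi x^2\tau}3}f(\tau)\,\eta(2i\tau)\,d\tau=\frac{\sqrt3\sinh(2\pi x/3)}{\pi x}\int_\R e^{ixu}\omega_f(u)\,du .
\end{equation}
\end{proposition}

These two theorems are also recalled in~\cite[Section 3]{SXZ24}. The form of $\omega_f$ and its evenness express the invariance of the Liouville field on the annulus under adding constants and under exchanging the boundaries. For $f=1$ we get $\widehat1(x)=\frac{\sqrt3\sinh(2\pi x/3)}{2x\cosh\pi x}$.

\section{The first crossing}\label{sec:first}

Proposition~\ref{prop:loop}(a) is stated in capacity time, while boundary lengths are tractable in natural time. The next lemma connects the two.

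\begin{lemma}\label{lem:clock}
Let $\alpha\in\{\gamma,\bg\}$. For every $(\cF_s)$-predictable $\Phi\ge0$ and every measurable $G\ge0$,
\begin{equation}\label{eq:clock}
(\LF^{\alpha,\gamma}(a)\otimes\SLE)\Big[\int_0^\infty\Phi_{s(t)}G(\phi_t)\,dt\Big]=C\,\E\Big[\int_0^{S_0}\Phi_s\,\LF^{\alpha,-\gamma/2}(\ell_s)[G]\,ds\Big].
\end{equation}
\end{lemma}

\begin{proof}
Weighting by $1/M_{\varepsilon\D}(\phi_t)$ turns the case $\alpha=\bg$ into the case $\alpha=\gamma$, so we take $\alpha=\bg$. A function of the boundary length can be absorbed into $\Phi$, since $\ell$ has only countably many jumps. We may therefore assume that $G$ is bounded and invariant under adding constants to the field. Put
\[
I(t)=\int_0^tG(\phi_{t'})\,dt',\qquad u(t)=\int_0^{s(t)}\ell_s^{-3/2}ds .
\]
Adding $c$ to the field multiplies lengths by $e^{\gamma c/2}$ and natural time by $e^{3\gamma c/4}$. So $I$ and $u$ depend only on the field modulo constants and on the driving function $\xi$.

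\emph{Step 1: ergodic limits in capacity time.} Let $\mathbf P_*$ be the law of $(\phi,\xi)$ in Proposition~\ref{prop:MS}, and write $\xi^{(t)}=\xi_{t+\cdot}-\xi_t$. The flow $(\phi_t,\xi^{(t)})$ is stationary under $\mathbf P_*$, and $I$ and $u$ are nonnegative additive functionals of it. By Birkhoff's theorem, $I(t)/t$ and $u(t)/t$ have limits in $[0,\infty]$ that are invariant under the flow.

Let $L$ be one of these limits. The domains $D_t$ shrink to $0$, so $L$ depends only on $\xi$ and on the germ of $\phi$ at $0$. The germ $\sigma$-field of the free field is trivial, so $L=l(\xi)$ a.s.\ for some function $l$. By stationarity and invariance, $l(\xi)=l(\xi^{(t)})$ a.s.\ for every $t$. Kolmogorov's zero-one law now shows that $L$ is constant. Thus
\begin{equation}\label{eq:erg}
I(t)/t\to\mathbf E_*[G],\qquad u(t)/t\to\bar u:=\mathbf E_*[u(1)]\in(0,\infty].
\end{equation}
Let $\mathbf P$ be the probability measure proportional to $\LF^{\bg,\gamma}(a)\otimes\SLE$. Near $0$ and modulo constants, the law of the field under $\mathbf P$ is absolutely continuous with respect to its law under $\mathbf P_*$. So~\eqref{eq:erg} also holds $\mathbf P$-a.s.

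\emph{Step 2: the clock $u$.} By Proposition~\ref{prop:GM}(b) and~\eqref{eq:mass}, under $\mathbf P$ the process $\ell$ is the transform of the killed stable process by $\ell^{1/2}$. This is the stable process conditioned to stay positive. It has infinite lifetime, and $u(t)\to\infty$ by self-similarity. Let $t(u)$ be the inverse of $u(t)$.

The time $s(t(u))$ is a stopping time for $(\cF_s)$. By Proposition~\ref{prop:GM}(b), the pair $(\phi_{t(u)},\xi^{(t(u))})$, taken modulo constants, is independent of $\cF_{s(t(u))}$ and has the law of $(\phi,\xi)$. Hence $u\mapsto I(t(u))$ has stationary increments, and
\[
\mathbf E\big[I(t(u_2))-I(t(u_1))\mid\cF_{s(t(u_1))}\big]=c_G(u_2-u_1),\qquad c_G:=\mathbf E[I(t(1))].
\]
By Birkhoff's theorem and~\eqref{eq:erg}, $c_G=\mathbf E[\lim_{u\to\infty}I(t(u))/u]=\mathbf E_*[G]/\bar u$. Taking $G=1$, for which $c_G>0$, shows that $\bar u<\infty$.

\emph{Step 3.} The last display and a monotone class argument give
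\[
\mathbf E\int_0^\infty\Phi_{s(t)}G(\phi_t)\,dt=\frac{\mathbf E_*[G]}{\bar u}\;\mathbf E\int_0^\infty\Phi_s\,\ell_s^{-3/2}ds .
\]
Multiply by $|\LF^{\bg,\gamma}(a)|$ and use Proposition~\ref{prop:GM}(b). The right side becomes $C\,\E\int_0^{S_0}\Phi_s\,\ell_s^{-1}\,\mathbf E_*[G]\,ds$. This proves~\eqref{eq:clock}, because $\LF^{\bg,-\gamma/2}(\ell)[G]=C\ell^{-1}\mathbf E_*[G]$.
\end{proof}

For a quad whose left, bottom, right and top sides have lengths $\ell,a,\ell',b$, define
\[
\Pi_n(\ell,a,\ell',b)=\QD(\ell,a,\ell',b)[\pi_n].
\]
We set $\Pi_n=0$ if one of the arguments is not positive.

\begin{proposition}\label{prop:first}
For $j\ge2$ and almost every $a,b>0$,
\[
a\,\BA(a,b)[F_j(\tau)]=C\int_0^\infty\E\big[\Pi_{j-2}(Y_s-\uY_s,\ a+\uX_s+\uY_s,\ X_s-\uX_s,\ b)\big]\,ds .
\]
\end{proposition}

\begin{proof}
Sample a field, a radial SLE$_6$ and a loop from $\LF^{\gamma,\gamma}(a)\otimes\SLE\otimes\Loop$. Let $H$ be the filled loop and $b$ its quantum length. For a test function $f\ge0$, we integrate $f(b)1_E\pi_{j-2}(\cQ)$ in two ways.

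Integrating first over the curve and using~\eqref{eq:F} and Proposition~\ref{prop:loop}(c), we get
\[
C\int f(b)\,b^{-1/2}\,a\,\BA(a,b)[F_j(\tau)]\,db .
\]
Now integrate first over the loop. By Proposition~\ref{prop:loop}(a), this gives an integral over the capacity time $t$ and over a bubble drawn on $\phi_t$. With $s=s(t)$, the event $E$ is $\{a+\uX_s+\uY_s>0\}$. The quad $\cQ$ is the outside of the bubble, with two more corners at quantum distances $Y_s-\uY_s$ and $X_s-\uX_s$ from the root. The integrand is thus a function of $(X,\uX,Y,\uY)_s$ and of $\phi_t$, and Lemma~\ref{lem:clock} extends to such functions by a monotone class argument.

After applying that lemma with $\alpha=\gamma$, the bubble is drawn on a sample of $\LF^{\gamma,-\gamma/2}(\ell_s)$. By Proposition~\ref{prop:loop}(b), its outside has law $Cb^{-1/2}\QD(\ell_s,b)\,db$. Adding the two corners and comparing with the first expression gives the claim.
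\end{proof}

\section{Derivation of the crossing formulae}\label{sec:derive}

Fix $\mu_1,\mu_2>0$. We write $v=p^{1/3}$ and $\lambda=p^{2/3}$, and use the same letters with primes. Put $\zeta=e^{i\pi/3}$ and $c=\frac{\sqrt3}{2\pi}$. For $\mu=m^2$ with $m>0$, define
\[
V_\mu(p)=\frac{1-\mu/\lambda}{1-(\mu/\lambda)^{3/2}}=\frac{v(v+m)}{v^2+vm+m^2},\qquad V=V_{\mu_1}V_{\mu_2},\qquad (Kf)(p)=c\int_0^\infty\frac{V(p')f(p')}{p+p'}\,dp' .
\]
Rotating $p$ by $e^{\pm i\pi}$ means multiplying $v$ by $\zeta^{\pm1}$. Factoring $1-(\mu/\lambda)^3$ gives
\begin{equation}\label{eq:WH}
V_\mu(p)\,V_\mu(e^{\pm i\pi}p)=\big(1-\zeta^{\pm2}\mu/\lambda\big)^{-1}.
\end{equation}
Let $f$ be a rational function of $v$ that is $O(v^{-1})$ at $0$ and $O(v^{-2})$ at infinity, with no other pole in $|\arg v|\le\pi/3$. Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
f(p)=\frac1{2\pi i}\int_0^\infty\frac{f(e^{-i\pi}p')-f(e^{i\pi}p')}{p+p'}\,dp',\quad\text{that is,}\quad f=K\cL f,\quad\cL f(p):=\frac{f(e^{-i\pi}p)-f(e^{i\pi}p)}{i\sqrt3\,V(p)}.
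\end{equation}

\subsection{Crossings of a quantum disk}

We use two standard fluctuation identities~\cite[Chapters 6 and 8]{Kyp14}. First, let $n_s(\ell)\,d\ell=\E[e^{\mu_1\uX_s};X_s-\uX_s\in d\ell]$. The Wiener--Hopf factorization reads
\begin{equation}\label{eq:n}
\int_0^\infty e^{-ps}n_s(\ell)\,ds=p^{-1/3}V_{\mu_1}(p)\,e^{-\lambda\ell}.
\end{equation}
Second, let $S_\ell$ be the first time that $X<-\ell$, and let $O_\ell=-\ell-X_{S_\ell}$ be the overshoot. Write $\mu_2=m^2$. For $w>0$, the Pecherskii--Rogozin identity reads
\begin{align}
\int_0^\infty e^{-\lambda\ell}\,\E[e^{-w^3S_\ell-\mu_2O_\ell}]\,d\ell
&=\frac1{v^2-m^2}\Big(1-\frac{(w^2-v^2)(w^3-m^3)}{(w^3-v^3)(w^2-m^2)}\Big)\notag\\
&=\frac{wv+wm+vm}{(v+m)(w+m)(w^2+wv+v^2)}.\label{eq:PR}
\end{align}
Define
\[
D_n(p,p')=\int_{\R_+^4}e^{-\lambda\ell-\mu_1a-\lambda'\ell'-\mu_2b}\,\Pi_n(\ell,a,\ell',b)\,d\ell\,da\,d\ell'\,db .
\]

\begin{lemma}\label{lem:K}
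We have $D_n=KD_{n-1}$ for $n\ge1$, where $K$ acts on the first variable.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:GM}(a) to~\eqref{eq:pi} at the time $S=S_\ell$. This gives
\[
\Pi_n(\ell,a,\ell',b)=\E[\Pi_{n-1}(Y_S-\uY_S,\ a+\uY_S,\ \ell',\ b-O_\ell)].
\]
At $w=\zeta v'$, the imaginary part of~\eqref{eq:PR} equals $-\frac{\sqrt3}2\,\frac{v'V_{\mu_2}(p')}{p+p'}$. Apply~\eqref{eq:cauchy} in the variable $w^3$ and invert the Laplace transform in time:
\[
\int_0^\infty e^{-\lambda\ell}\,\E[e^{-\mu_2O_\ell};S_\ell\in ds]\,d\ell=\Big(c\int_0^\infty\frac{v'V_{\mu_2}(p')}{p+p'}\,e^{-p's}\,dp'\Big)ds .
\]
The process $Y$ is independent of $X$, so we can now integrate over $s$ using~\eqref{eq:n}. This turns $v'e^{-p's}$ into $V_{\mu_1}(p')$ times $D_{n-1}$ evaluated at $p'$. All integrands are nonnegative, so the order of integration does not matter.
\end{proof}

\begin{lemma}\label{lem:disk}
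For $j\ge2$,
\begin{equation}\label{eq:disk}
(D_{j-2}-D_j)(p,p')=C\int_{\R_+^j}\frac{\prod_{i=1}^jcV(p_i)\,dp_i}{(p+p_1)(p_1+p_2)\cdots(p_{j-1}+p_j)(p_j+p')}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Pi_0=(\ell+a+\ell'+b)^{-5/2}$, we have
\begin{equation}\label{eq:D0}
D_0=\frac1{\Gamma(5/2)}\int_0^\infty\frac{x^{3/2}\,dx}{(x+\mu_1)(x+\mu_2)(x+\lambda)(x+\lambda')}=-\frac\pi{\Gamma(5/2)}\,f,
\end{equation}
where $f$ is the divided difference of $x^{3/2}$ at $\mu_1,\mu_2,\lambda,\lambda'$. By continuity we may assume that $\mu_1,\mu_2,\lambda'$ are distinct. Let $\mathsf P$ be the quadratic polynomial that agrees with $x^{3/2}$ at these three points, and let $\mathsf N(x)=(x-\mu_1)(x-\mu_2)$. Then
\[
f(p)=\frac{p-\mathsf P(\lambda)}{\mathsf N(\lambda)(\lambda-\lambda')}.
\]
This is a rational function of $v$ whose poles are negative, and it is $O(v^{-2})$ at infinity. The poles of $\cL f$ have argument $\pm2\pi/3$ or $\pi$, apart from at most a simple pole at $0$. So~\eqref{eq:cauchy} applies to both $f$ and $\cL f$, and $f=K^2\cL^2f$.

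To compute $\cL^2f$, let $\epsilon$ range over the cube roots of unity. Let $f_\epsilon$ be $f$ with $\lambda$ replaced by $\epsilon\lambda$ and $p$ unchanged. For $\epsilon\ne1$ this is the rotation of $p$ by $e^{\pm2\pi i}$. By~\eqref{eq:WH},
\[
\cL^2f=-\frac1{3\lambda^2}\sum_{\epsilon\ne1}\epsilon\,\mathsf N(\epsilon\lambda)(f_\epsilon-f).
\]
Since $\sum_\epsilon\epsilon\,\mathsf N(\epsilon\lambda)=3\lambda^2$, it follows that
\[
\cL^2f-f=-\frac1{3\lambda^2}\sum_\epsilon\epsilon\,\frac{p-\mathsf P(\epsilon\lambda)}{\epsilon\lambda-\lambda'}=-\frac{p-p'}{3\lambda^2}\sum_\epsilon\frac\epsilon{\epsilon\lambda-\lambda'}=-\frac{p-p'}{\lambda^3-\lambda'^3}=-\frac1{p+p'}.
\]
In the second equality we used that $(\mathsf P(x)-p')/(x-\lambda')$ is a polynomial of degree at most one, which the sum over $\epsilon$ annihilates. Hence $D_0-K^2D_0$ is a positive constant times $K^2$ applied to $p\mapsto1/(p+p')$. Apply $K^{j-2}$ and use Lemma~\ref{lem:K}.
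\end{proof}

\subsection{The annulus as a trace}

Let $\omega_j=\omega_{P_j}$ be as in Proposition~\ref{prop:KPZ}, and put $y=\log(\mu_1/\mu_2)$.

\begin{lemma}\label{lem:ann}
For $j\ge2$, with the convention $p_{j+1}=p_1$,
\begin{equation}\label{eq:ann}
\int_\R\frac{\omega_j(u)}{1+e^{u-y}}\,du=-C\int_{\R_+^j}\mu_1\partial_{\mu_1}\log V(p_1)\prod_{i=1}^j\frac{cV(p_i)\,dp_i}{p_i+p_{i+1}} .
\end{equation}
\end{lemma}

\begin{proof}
The left side equals $\mu_1\iint e^{-\mu_1a-\mu_2b}\,a\,\BA(a,b)[P_j]\,da\,db$. By Proposition~\ref{prop:first}, this is
\[
C\mu_1\int_{\R_+^4}e^{-\mu_1a-\mu_2b}\,(\Pi_{j-2}-\Pi_j)(\ell,a,\ell',b)\Big(\int_0^\infty n_s(\ell)n_s(\ell')\,ds\Big)d\ell\,da\,d\ell'\,db .
\]
Evaluate the inner integral by Plancherel's theorem and~\eqref{eq:n}. For real $x$, equation~\eqref{eq:WH} gives
\begin{equation}\label{eq:abs}
|V_{\mu_1}(ix)|^2=(1+\mu_1|x|^{-2/3})^{-1}.
\end{equation}
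The left side of~\eqref{eq:ann} therefore equals
\[
C\mu_1\int_\R\frac{(D_{j-2}-D_j)(ix,-ix)}{\mu_1+|x|^{2/3}}\,dx .
\]
Fubini's theorem applies here and below, because $0\le\Pi_{j-2}-\Pi_j\le\Pi_0$ and $D_0(p,p)=O(1\wedge p^{-1})$ by~\eqref{eq:D0}.

Insert~\eqref{eq:disk}, which extends analytically to these arguments, and use
\[
\frac1{(p_1+ix)(p_j-ix)}=\frac1{p_j+p_1}\Big(\frac1{p_1+ix}+\frac1{p_j-ix}\Big).
\]
The factor $1/(p_j+p_1)$ closes the product into a cycle, and the two terms contribute equally. What remains is the integral over $x$. Poisson's formula for the harmonic function $\log|V_{\mu_1}|$ on the right half-plane, together with~\eqref{eq:abs}, gives
\[
\frac1{2\pi}\int_\R\frac{p_1\,dx}{(p_1^2+x^2)(\mu_1+|x|^{2/3})}=-\partial_{\mu_1}\log V_{\mu_1}(p_1).\qedhere
\]
\end{proof}

We now change to the variable $z=\log\lambda$. Put
\[
U(z)=\frac{1-e^{-z}}{1-e^{-3z/2}},\qquad V_{z_1,z_2}(z)=U(z-z_1)U(z-z_2),\qquad\kappa(z)=\frac{3\sqrt3}{8\pi\cosh(3z/4)},
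\]
and, with $x_{j+1}=x_1$,
\[
\Psi_j(z_1,z_2)=\frac1j\int_{\R^j}\Big(\prod_{i=1}^jV_{z_1,z_2}(x_i)-\prod_{i=1}^jV_{0,0}(x_i)\Big)\prod_{i=1}^j\kappa(x_i-x_{i+1})\,dx .
\]
The function $U$ is analytic for $|\operatorname{Im}z|<4\pi/3$. It tends exponentially fast to $0$ as $\operatorname{Re}z\to-\infty$ and to $1$ as $\operatorname{Re}z\to+\infty$. So the integral converges, and $\Psi_j$ is symmetric and analytic for $|\operatorname{Im}z_1|,|\operatorname{Im}z_2|<4\pi/3$. The right side of~\eqref{eq:ann} is $-C\,\partial_{z_1}\Psi_j(\log\mu_1,\log\mu_2)$. The following identity is proved in Section~\ref{sec:trace}.

\begin{lemma}\label{lem:trace}
Let $\psi_j(y)=\Psi_j(\frac y2,-\frac y2)$ and $k(\theta)=\frac{\sqrt3}{2\cosh\theta}$. For $j\ge1$ and $y\in\R$,
\begin{equation}\label{eq:trace}
\psi_j\big(y+\tfrac{2\pi i}3\big)-\psi_j\big(y-\tfrac{2\pi i}3\big)=\frac1{2\pi ij}\int_\R k(\theta)^j\tanh\big(\theta+\tfrac y2\big)\,d\theta .
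\end{equation}
\end{lemma}

\subsection{Proof of the main results}

\begin{proof}[Proof of Proposition~\ref{prop:P} given Lemma~\ref{lem:trace}]
Let $\varrho(y)=(2\cosh\frac y2)^{-2}$ and $k_j(u)=k(u/2)^j$. Write $\Theta(y)$ for the left side of~\eqref{eq:ann}. Its derivative $\Theta'=\omega_j*\varrho$ is even, and it is analytic for $|\operatorname{Im}y|<\pi$. By~\eqref{eq:ann} and the symmetry of $\Psi_j$, we have $-C\psi_j'(y)=\frac12(\Theta(y)-\Theta(-y))$. Hence $-C\psi_j''=\omega_j*\varrho$. Differentiating~\eqref{eq:trace} twice gives
\[
(\omega_j*\varrho)\big(y+\tfrac{2\pi i}3\big)-(\omega_j*\varrho)\big(y-\tfrac{2\pi i}3\big)=\frac{iC}j\,(k_j*\varrho)'(y).
\]
Take Fourier transforms. The transform of $\varrho$ is $\pi x/\sinh\pi x$, which does not vanish, so
\[
\sinh\big(\tfrac{2\pi x}3\big)\int_\R e^{ixu}\omega_j(u)\,du=\frac{Cx}j\int_\R e^{ixu}k_j(u)\,du=Cx\,\frac{3^{j/2}}{j!}\,\big|\Gamma\big(\tfrac j2+ix\big)\big|^2 .
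\]
By~\eqref{eq:KPZ}, there is a constant $C_0$, independent of $j$, such that
\begin{equation}\label{eq:Phat}
\widehat P_j(x)=C_0\,\frac{3^{j/2}}{j!}\,\big|\Gamma\big(\tfrac j2+ix\big)\big|^2 .
\end{equation}

For $|\varphi|<\pi/2$ we have
\begin{equation}\label{eq:gen}
\sum_{j\ge0}\frac{(2\sin\varphi)^j}{j!}\big|\Gamma\big(\tfrac j2+ix\big)\big|^2=\frac\pi x\Big(\frac{\cosh2\varphi x}{\sinh\pi x}+\frac{\sinh2\varphi x}{\cosh\pi x}\Big)=\frac{2\pi\cosh((\pi+2\varphi)x)}{x\sinh2\pi x}.
\end{equation}
Indeed, both sides solve $\partial_\varphi^2f=4x^2f$ with the same initial data. Since $F_2=\sum_{n\ge1}P_{2n}$, taking $\varphi=\pi/3$ gives
\[
\widehat F_2(x)=C_0\,\frac{\pi(\cosh(2\pi x/3)-1)}{x\sinh\pi x}.
\]
As $F_2(\tau)\to1$ when $\tau\to0$, we have $\widehat F_2(x)/\widehat1(x)\to1$ when $x\to\infty$. This forces $C_0=\frac{\sqrt3}{2\pi}$.

Now let $\sqrt3\,t=2\sin\varphi$. From the first series in~\eqref{eq:Z},
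\[
\int_0^\infty e^{-\frac{2\pi x^2\tau}3}Z(t)\,\eta(2i\tau)\,d\tau=\frac{2\sqrt3}\pi\sum_{m\in\Z}\frac{\cos(m(\frac\pi2-\varphi))}{m^2+4x^2}=\frac{\sqrt3\cosh((\pi+2\varphi)x)}{x\sinh2\pi x}.
\]
The two series in~\eqref{eq:Z} show that $Z(t)\eta(2i\tau)$ is bounded in $\tau$, uniformly for complex $t$ near $0$. So we may take Taylor coefficients under the integral. By~\eqref{eq:Phat} and~\eqref{eq:gen}, the functions $P_j$ and $[t^j]Z$ have the same transform, and hence they agree for almost every $\tau$. It follows that $F_j=\sum_{n\ge0}[t^{j+2n}]Z$ almost everywhere. The left side is monotone in $\tau$ and the right side is continuous, so they agree everywhere.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cardy} and~\ref{thm:all}]
Since $J=2N$, Theorem~\ref{thm:cardy} is the case $j=2n$ of Proposition~\ref{prop:P}. Its explicit series comes from the coefficients of $T_{2s}$.

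For $M\ge2$, binomial inversion in Lemma~\ref{lem:switch} gives
\[
2z_M^\delta=\sum_{j\ge M}(-1)^{j-M}\binom jM\P^{(j)}[J=j].
\]
The uniform exponential tail of $J$ allows us to pass to the limit, and we obtain $2z_M^\delta\to[u^M]Z(u-1)$. This gives the law of $\mathsf w$.

For polychromatic $\sigma$, the event $\mathcal A_\sigma$ holds exactly when both colors cross and some rotation of $\mathsf w$ contains $\sigma$ as a subsequence. Thus $\P[\mathcal A_\sigma]=\sum_Mc_\sigma(M)z_M^\delta$. The uniform tail of the length of $\mathsf w$ gives the first equality in~\eqref{eq:main}. The second is a rearrangement of an absolutely convergent double series, since $c_\sigma(M)\le2^M$ and the coefficients of $T_m$ grow at most exponentially in $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mono}]
The event $\mathcal A_{B^kW}$ is the intersection of the increasing event $\mathcal A_{B^k}$ with the decreasing event $\mathcal A_W$. Harris' inequality and a union bound give
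\[
p_{B^kW}/p_B\ \le\ p_{B^k}\ \le\ p_{B^kW}+1-p_B .
\]
By~\cite[Theorem 1.1]{SXZ24}, $1-p_B=q^{1/3}+O(q)$. Since $\rho(1)=1$, $\rho(0)=3$ and $\rho(-1)=5$, equation~\eqref{eq:BkW} and the second series in~\eqref{eq:Z} give
\[
p_{B^kW}=1-q^{\frac13}-\sum_{i<k}[t^i]\,q^{\frac{\rho(t)^2-1}{24}}+O(\tau^{1-k}q).
\]
The two bounds differ by $(1-p_B)(1-p_{B^kW}/p_B)=O(\tau^{1-k}q^{2/3})$.
\end{proof}

\section{The trace identity: proof of Lemma~\ref{lem:trace}}\label{sec:trace}

Both sides of~\eqref{eq:trace} are real analytic in $y$, so it is enough to treat small $y$. Put $\mu_1=e^{y/2}$ and $\mu_2=e^{-y/2}$.

We work on $L^2(\R,dz)$. A function of $z$ acts by multiplication, and a function of $\theta$ acts as the Fourier multiplier taking that value on $e^{3i\theta z/2\pi}$. The shift $\sS f(z)=f(z+\frac{2\pi i}3)$ is the multiplier $e^{-\theta}$. Convolution with $\kappa$ is the operator $\sC=k(\theta)=\sqrt3(\sS+\sS^{-1})^{-1}$. Let $U_i(z)=U(z-\log\mu_i)$, and define
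\[
V^\pm(z)=U_1\big(z\mp\tfrac{\pi i}3\big)\,U_2\big(z\pm\tfrac{\pi i}3\big),\qquad K_\pm=\sC V^\pm .
\]
The weights $V^\pm$ are those that appear in $\psi_j(y\pm\frac{2\pi i}3)$. They are analytic for $|\operatorname{Im}z|<\pi$, and $V^\pm$ and $e^{-z}V^\pm$ are bounded on $\R$. Finally, set
\[
\sm=\frac{\mu_2\sS+\mu_1\sS^{-1}}{\sS+\sS^{-1}}=\frac{\cosh(\theta+y/2)}{\cosh\theta},\qquad \mathsf A=(\sm+e^{-z})V^- .
\]

\begin{lemma}\label{lem:sim}
For small real $y$, the bounded operator $\mathsf A$ is invertible, and $K_+=\mathsf AK_-\mathsf A^{-1}$.
\end{lemma}

\begin{proof}
In the variable $z$, equation~\eqref{eq:WH} reads $U_i(z+\frac{\pi i}3)U_i(z-\frac{\pi i}3)=(1+\mu_ie^{-z})^{-1}$. Using $\mu_1\mu_2=1$, we get
\[
(\mu_2+e^{-z})V^\pm=\mu_2\frac{U_2}{U_1}\big(z\pm\tfrac{\pi i}3\big),\qquad(\mu_1+e^{-z})V^\pm=\mu_1\frac{U_1}{U_2}\big(z\mp\tfrac{\pi i}3\big).
\]
So $\sS$ sends $(\mu_2+e^{-z})V^-$ to $(\mu_2+e^{-z})V^+$, and $\sS^{-1}$ sends $(\mu_1+e^{-z})V^-$ to $(\mu_1+e^{-z})V^+$. If $g$ is a translate of a Gaussian, we therefore have
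\[
(\mu_2\sS+\mu_1\sS^{-1})(V^-g)+(\sS+\sS^{-1})(e^{-z}V^-g)=V^+\big[(\mu_2\sS+\mu_1\sS^{-1})g+e^{-z}(\sS+\sS^{-1})g\big].
\]
All functions being shifted are analytic and rapidly decaying in $|\operatorname{Im}z|\le\frac{2\pi}3$, so the shifts act on them as Fourier multipliers. Apply $\sC$, and write $g=\sC f$ with $f=(\sS+\sS^{-1})g/\sqrt3$. This gives
\[
(\sm+e^{-z})V^-\sC f=\sC V^+(\sm+e^{-z})f .
\]
Such $f$ span a dense subspace, and both sides are bounded operators applied to $f$. So the identity holds on $L^2$. Multiplying on the right by $V^-$ gives $\mathsf AK_-=K_+\mathsf A$.

At $y=0$ we have $\sm=1$ and $V^-=(1+e^{-z})^{-1}$, so $\mathsf A$ is the identity. Since $\mathsf A$ is norm continuous in $y$, it is invertible for small $y$.
\end{proof}

The operators $K_\pm^j$ are not of trace class, and the difference of their regularized traces comes entirely from $z=+\infty$. Let $\chi$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $\chi_\Lambda=\chi(\cdot-\Lambda)$. The operator $\chi_\Lambda K_\pm$ has a Schwartz kernel. So does the commutator $[\chi,\sm]$, whose kernel is a constant times
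\[
\frac{\chi(z)-\chi(z')}{\sinh(3(z-z')/4)} .
\]
Both are therefore of trace class. Writing the traces as integrals and using dominated convergence, we find
\begin{equation}\label{eq:reg}
j\big(\psi_j(y+\tfrac{2\pi i}3)-\psi_j(y-\tfrac{2\pi i}3)\big)=\lim_{\Lambda\to\infty}\big(\tr\chi_\Lambda K_+^j-\tr\chi_\Lambda K_-^j\big).
\end{equation}
By Lemma~\ref{lem:sim} and the cyclicity of the trace,
\[
\tr\chi_\Lambda K_+^j-\tr\chi_\Lambda K_-^j=\tr\big([\chi_\Lambda,\mathsf A]\,K_-^j\mathsf A^{-1}\big)=\tr\big([\chi_\Lambda,\sm]\,V^-K_-^j\mathsf A^{-1}\big).
\]

Conjugate by the translation by $\Lambda$. The commutator becomes the fixed trace class operator $[\chi,\sm]$. As $\Lambda\to\infty$, the translates of $V^-$, $K_-$ and $\mathsf A$ converge strongly to $1$, $\sC$ and $\sm$, with bounded norms. The translates of $\mathsf A^{-1}$ have constant norm and $\sm$ is invertible, so they converge strongly to $\sm^{-1}$. Hence the limit in~\eqref{eq:reg} is $\tr([\chi,\sm]\,\sC^j\sm^{-1})$.

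Let $\check\sm$ and $\check g$ be the convolution kernels of $\sm$ and of $g=k^j/\sm$. Since $\int_\R(\chi(z)-\chi(z-u))\,dz=-u$, Parseval's identity gives
\[
\tr([\chi,\sm]\,g)=-\int_\R u\,\check\sm(u)\,\check g(-u)\,du=\frac1{2\pi i}\int_\R\sm'(\theta)\,g(\theta)\,d\theta .
\]
Finally, $\sm'/\sm=\tanh(\theta+\frac y2)-\tanh\theta$. The second term integrates to zero against the even function $k^j$. This proves~\eqref{eq:trace}.\qed

\begin{thebibliography}{NQSZ23}
\small
\bibitem[ADA99]{ADA99} M. Aizenman, B. Duplantier and A. Aharony. Path-crossing exponents and the external perimeter in 2D percolation. \emph{Phys. Rev. Lett.} 83, 1999.
\bibitem[ARS21]{ARS21} M. Ang, G. Remy and X. Sun. FZZ formula of boundary Liouville CFT via conformal welding. arXiv:2104.09478.
\bibitem[ARS22]{ARS22} M. Ang, G. Remy and X. Sun. The moduli of annuli in random conformal geometry. arXiv:2203.12398.
\bibitem[Cai26]{Cai26} G. Cai. Monochromatic arm exponents for critical planar percolation. arXiv:2611.05101.
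\bibitem[Car02]{Car02} J. Cardy. Crossing formulae for critical percolation in an annulus. \emph{J. Phys. A} 35, 2002.
\bibitem[Car06]{Car06} J. Cardy. The $O(n)$ model on the annulus. \emph{J. Stat. Phys.} 125, 2006.
\bibitem[CN07]{CN07} F. Camia and C. M. Newman. Critical percolation exploration path and SLE$_6$: a proof of convergence. \emph{Probab. Theory Related Fields} 139, 2007.
\bibitem[DJS09]{DJS09} J. Dubail, J. L. Jacobsen and H. Saleur. Conformal two-boundary loop model on the annulus. arXiv:0812.2746.
\bibitem[DMS21]{DMS21} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.
\bibitem[Dub04]{Dub04} J. Dub\'edat. Critical percolation in annuli and SLE$_6$. \emph{Comm. Math. Phys.} 245, 2004.
\bibitem[GM18]{GM18} E. Gwynne and J. Miller. Chordal SLE$_6$ explorations of a quantum disk. \emph{Electron. J. Probab.} 23, 2018.
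\bibitem[HH73]{HH73} J. W. Helton and R. E. Howe. Integral operators: commutators, traces, index and homology. In \emph{Lecture Notes in Math.} 345, Springer, 1973.
\bibitem[Kos89]{Kos89} I. K. Kostov. $O(n)$ vector model on a planar random lattice: spectrum of anomalous dimensions. \emph{Modern Phys. Lett. A} 4, 1989.
\bibitem[Kyp14]{Kyp14} A. E. Kyprianou. \emph{Fluctuations of L\'evy Processes with Applications}, 2nd ed. Springer, 2014.
\bibitem[LW04]{LW04} G. F. Lawler and W. Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128, 2004.
\bibitem[MS16]{MS16} J. Miller and S. Sheffield. Quantum Loewner evolution. \emph{Duke Math. J.} 165, 2016.
\bibitem[MS19]{MS19} J. Miller and S. Sheffield. Liouville quantum gravity spheres as matings of finite-diameter trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019.
\bibitem[MW26]{MW26} J. Miller and W. Werner. On the direct SLE-martingale approach to the integrability of conformal loop ensembles. arXiv:2610.31648.
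\bibitem[NQSZ23]{NQSZ23} P. Nolin, W. Qian, X. Sun and Z. Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050.
\bibitem[Smi01]{Smi01} S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris} 333, 2001.
\bibitem[SW01]{SW01} S. Smirnov and W. Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8, 2001.
\bibitem[SXZ24]{SXZ24} X. Sun, S. Xu and Z. Zhuang. Annulus crossing formulae for critical planar percolation. arXiv:2410.04767.
\bibitem[Wer08]{Wer08} W. Werner. The conformally invariant measure on self-avoiding loops. \emph{J. Amer. Math. Soc.} 21, 2008.
\bibitem[Wu23]{Wu23} D. Wu. The SLE bubble measure via conformal welding of quantum surfaces. arXiv:2302.13992.
\bibitem[Zha04]{Zha04} D. Zhan. Stochastic Loewner evolution in doubly connected domains. \emph{Probab. Theory Related Fields} 129, 2004.
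\end{thebibliography}

\end{document}
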